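\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\DD}{\mathfrak D}

\begin{document}

\title[Euclidean minima of definite lattices]
{On the Euclidean minima of\\ totally definite lattices and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a totally definite integral quadratic lattice of rank at least two over a totally real number field $k$. We bound the Euclidean minimum of $L$ from below in terms of the discriminant of $k$, with an exponent independent of the degree. In particular, the Euclidean minimum of a cyclotomic field of absolute discriminant $D$ is at least $D^{1/6-o(1)}$. Using the recent zero-free half-plane for Dedekind zeta functions, we also prove that only finitely many pairs $(k,L)$ have Euclidean minimum below a given bound. This contains Clark's finiteness conjecture for Euclidean quadratic forms in all ranks other than one.
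\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a totally real number field, with degree $n$, discriminant $d$ and ring of integers $\OO$. By a {\it lattice} of rank $r$ over $k$ we mean a finitely generated $\OO$-module $L$ which spans a totally positive definite quadratic space $(V,Q)$ of dimension $r$ over $k$ and satisfies $Q(L)\subseteq\OO$. Its {\it Euclidean minimum} is
$$M(L):=\sup_{\xi\in V}\ \inf_{x\in L}\ N_{k/\Q}\,Q(\xi-x).$$
For a given $\xi$ these norms have bounded denominators, so the infimum is attained. One calls $L$ {\it norm-Euclidean} if the infimum is less than $1$ for every $\xi$.

A basic example is the ring of integers of a CM field $K$ with maximal real subfield $k$, equipped with $Q=N_{K/k}$. Then $M(L)$ is the classical Euclidean minimum $M(K)$, whose history can be found in \cite{Lemmermeyer}.

Clark conjectured in \cite[Conj. 29]{Clark} that there are only finitely many totally definite norm-Euclidean quadratic forms, even as $k$ varies. He \cite{He} has proved finiteness for lattices of rank at least three, for rank two when the degree of $k$ is fixed, and for rank one when $k$ itself is fixed.

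Less is known about the size of the minimum. Davenport's theorem for fields of unit rank one gives $M(K)\gg D^{1/2}$ for quartic CM fields of absolute discriminant $D$; see \cite{Lemmermeyer}. For CM fields of degree at least $8$, Shapira and Wang \cite{ShapiraWang} showed that $M(K)$ is attained and computable. For cyclotomic fields, Bayer-Fluckiger \cite{Bayer} proved that $M(K)\leq 2^{-[K:\Q]}D^{1/2}$. We know of no earlier proof that the minima of cyclotomic fields are unbounded.

We settle the rank two case of Clark's conjecture, in the following stronger form.

\begin{thm}
\label{finite}
For every real number $B$ there are, up to isomorphism, only finitely many pairs $(k,L)$ with $L$ of rank at least two and $M(L)\leq B$.
\end{thm}

Rank one is not treated here. It includes the question of whether infinitely many totally real fields are norm-Euclidean.

Theorem \ref{finite} rests on a lower bound of Davenport's type, valid in every degree. Put $b(x,y)=Q(x+y)-Q(x)-Q(y)$. Let $\dd\subseteq\OO$ be the ideal generated by the determinants $\det(b(x_i,x_j))$ with $x_1,\ldots,x_r\in L$, and let $\delta\geq 1$ be its norm. Set
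$$\rho:=d^{1/n},\qquad \gamma_r:=1-\int_0^1(1-t^2)^{r-1}\,dt.$$
Thus $\gamma_2=\frac13$, $\gamma_3=\frac7{15}$, $\gamma_4=\frac{19}{35}$, and $\gamma_r$ increases to $1$.

\begin{thm}
\label{bound}
There is an effective absolute constant $c>0$ such that every lattice of rank $r\geq 2$ satisfies
$$M(L)\geq \left(\frac{c}{\log^4(3\rho)}\right)^{n}\delta^{1/r}\,d^{\,\gamma_r}.$$
\end{thm}

The exponent of $d$ is asymptotically best possible as $r\to\infty$, see Remark \ref{sharp}. For number fields we obtain:

\begin{cor}
\label{coro}
Let $K$ be a CM field of degree $2n$ and absolute discriminant $D$.
\begin{itemize}
\item[(i)] $M(K)\geq \big(c/\log^4(3D^{1/2n})\big)^n D^{1/6}$.
\item[(ii)] $M(K)\geq D^{1/6-o(1)}$ as $K$ runs through the cyclotomic fields.
\item[(iii)] $M(K)\to\infty$ as $K$ runs through all CM fields.
\end{itemize}
\end{cor}

By (ii) and Bayer-Fluckiger's bound, $\log M(K)$ has the order of magnitude of $\log D$ for all large cyclotomic fields.

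Theorem \ref{bound} is proved by comparing the size and the divisibility of a determinant. This is the principle of Silverman's inequality between heights and discriminants \cite{Silverman}, whose exponent decays with the degree, and of the determinant method \cite{BombieriPila,HeathBrown}. Fields of bounded root discriminant need a second argument. There we adapt an idea which Amoroso and Dvornicich \cite{AD2000,AD2003} applied to class groups: primes of small norm give rise to algebraic numbers whose heights are too small. We use the two results below, where $h$ is the absolute logarithmic Weil height.
\begin{itemize}
\item[(A)] (Amoroso and David \cite[Thm. 1.6]{AmorosoDavid}.) For each $m\geq1$ there are $c_m,\kappa_m>0$ such that any multiplicatively independent elements $\beta_1,\ldots,\beta_m$ of a number field of degree at most $g$ satisfy
$$h(\beta_1)\cdots h(\beta_m)\geq c_m\,g^{-1}(\log 3g)^{-\kappa_m}.$$
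\item[(B)] (Liu \cite[Thm. 17.1]{Liu}.) No Dedekind zeta function has a zero with real part greater than $7/8$.
\end{itemize}
Statement (B) is taken from a recent preprint, which builds on \cite{OpenAI} and on work of Cureton and Thorner. It enters only through Lemma \ref{primes}. Theorem \ref{bound} and parts (i) and (ii) of Corollary \ref{coro} use neither (A) nor (B).

\section{Proofs}
Fix integers $r\geq2$ and $\ell\geq 1$, and let $\nu_j=\binom{j+r-1}{r-1}$ be the number of monomials of degree $j$ in $r$ variables. Define
$$E:=\sum_{m=1}^{\ell}\left(1-\frac{\nu_{\ell-m}\nu_{\ell+m}}{\nu_\ell^2}\right)
=\ell-\sum_{m=1}^{\ell}\ \prod_{i=1}^{r-1}\left(1-\frac{m^2}{(\ell+i)^2}\right).$$
Take $j=\min(r-1,\ell)$ and keep only the first $j$ factors of each product. This gives $\ell-E\leq(\ell+j)I_j$, where $I_j=\int_0^1(1-t^2)^j\,dt\leq j^{-1/2}$. The right hand side is at most $\ell(1-\gamma_r)+\sqrt\ell$ if $j=r-1$, and at most $2\sqrt{\ell}$ if $j=\ell$. Hence
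\begin{equation}
\label{E}
\gamma_r-\frac{2}{\sqrt\ell}\leq \frac E\ell\leq 1.
\end{equation}

Let $S$ be a set of $s\geq1$ integers and put $R=\nu_\ell^s$. Given $r$-tuples $z_{i,u}$ of elements of a commutative ring, for $i\in S$ and $1\leq u\leq R$, we write
$$\Delta(z_{i,u}):=\det\Big(\prod_{i\in S}z_{i,u}^{a_i}\Big)_{a,u}.$$
The rows are indexed by the $R$ families $a=(a_i)_{i\in S}$ of multi-indices $a_i\in\Z_{\geq0}^r$ of total degree $\ell$.

\begin{lem}
\label{divide}
Let $A$ be a discrete valuation ring of characteristic zero and let $z_1,\ldots,z_R\in A[T]^r$. Then $\Delta(z_u(T_i))$ is divisible in $A[T_i:i\in S]$ by
$$\prod_{i,j\in S,\ i<j}(T_i-T_j)^{ER}.$$
\end{lem}

\begin{proof}
We may assume that $s\geq 2$, so that $ER$ is an integer. Let $W$ be the space of rational polynomials $P(Y,Z)$ that are homogeneous of degree $\ell$ in each of two $r$-tuples of variables $Y,Z$. For $1\leq t\leq\ell$, let $W_t$ consist of those $P$ whose partial derivatives of order $t-1$ with respect to $Z$ all vanish on $Z=Y$. There are $\nu_{t-1}$ such derivatives, and each restricts to a form of degree $2\ell-t+1$ in $Y$. Therefore
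$$\sum_{t=1}^{\ell}\dim W_t\geq\sum_{t=1}^{\ell}\big(\nu_\ell^2-\nu_{t-1}\nu_{2\ell-t+1}\big)=E\nu_\ell^2.$$
If $P\in W_t$, its $Z$-derivatives of lower order also vanish on $Z=Y$, by Euler's identity. So $W_1\supseteq W_2\supseteq\cdots$, and Taylor's formula shows that $(T_i-T_j)^t$ divides $P(z_u(T_i),z_u(T_j))$.

Fix $i<j$ in $S$. The rows of our matrix fall into $R/\nu_\ell^2$ blocks, according to the multi-indices other than $a_i$ and $a_j$. In each block, replace the monomial basis of $W$ by a basis adapted to the flag $(W_t)$. These are invertible row operations over $\Q$, and they show that $(T_i-T_j)^{ER}$ divides the determinant over the fraction field of $A$. The polynomials $T_i-T_j$ are primitive and pairwise coprime, so Gauss's lemma finishes the proof.
\end{proof}

Determinants of this kind also underlie the fusion products of Feigin and Loktev \cite{FeiginLoktev}.

\begin{proof}[Proof of Thm. \ref{bound}]
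Let $\tilde k$ be the Galois closure of $k$ and let $\sigma_1,\ldots,\sigma_n$ be the embeddings of $k$ in $\tilde k$. For a nonzero element or fractional ideal $\mathfrak a$ of $\tilde k$, put $\|\mathfrak a\|=|N\mathfrak a|^{1/[\tilde k:\Q]}$. For an element or ideal $\mathfrak a$ of $k$ we have $\|\sigma_i\mathfrak a\|=|N_{k/\Q}\mathfrak a|^{1/n}$.

\smallskip
{\it The parameters.} Put $\lambda=\log\rho$ and $x=64+\lambda^2$. By \cite[Thms. 9, 10]{RosserSchoenfeld}, we have $\sum_{x<p\leq2x}\log p\geq x/2$. Since $\sum_p v_p(d)\log p=n\lambda$, some prime $p\in(x,2x]$ satisfies $v_p(d)\leq 2n\lambda/x$. We take $\ell=p-1$.

Fix an embedding of $\tilde k$ in $\overline{\Q}_p$. Each $\sigma_i$ then induces a prime of $k$ above $p$. Let $S$ be the set of those $i$ for which this prime is unramified over $p$, and write $s=|S|=(1-\eta)n$. With the usual notation for ramification indices and residue degrees,
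$$n-s=\sum_{\pp\mid p,\ e_\pp>1}e_\pp f_\pp\leq 2\sum_{\pp\mid p}(e_\pp-1)f_\pp\leq 2v_p(d).$$
Thus $\eta\leq4\lambda/x$, and
\begin{equation}
\label{eta}
\eta\leq\tfrac14,\qquad \eta\lambda\leq4,\qquad \lambda\leq\sqrt\ell.
\end{equation}

\smallskip
{\it The determinant.} Let $y_1,\ldots,y_R\in L$ and let $F$ be a field containing $\tilde k$. For each $i\in S$, choose a basis of $V\otimes_{k,\sigma_i}F$. Let $G_i$ be its Gram matrix for the form $b/2$, and let $z_i(y)\in F^r$ be the coordinates of $y\otimes1$. Define
$$\Theta:=\Delta\big(z_i(y_u)\big)^2\,\prod_{i\in S}(\det G_i)^{\ell R/r}.$$
The $\ell$-th symmetric power of an $r\times r$ matrix $U$ has determinant $(\det U)^{\ell\nu_\ell/r}$. Hence a change of coordinates $z_i\mapsto Uz_i$ multiplies $\Delta$ by $(\det U)^{\ell R/r}$, while it multiplies $\det G_i$ by $(\det U)^{-2}$. It follows that $\Theta$ is independent of the bases, and lies in $\tilde k$.

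For every prime number $q$, the module $L\otimes\Z_q$ is free of rank $r$ over $\OO\otimes\Z_q$. When $F=\overline{\Q}_q$ we always use the bases induced by one basis of this module. Then $z_i(y)=\sigma_i z(y)$ with $z(y)\in(\OO\otimes\Z_q)^r$, and $\det G_i$ has the same valuation as $2^{-r}\sigma_i\dd$.

\smallskip
{\it Nonvanishing.} We work in $\overline{\Q}_p$, through the fixed embedding. If $\pp\mid p$ is unramified of degree $f$, the $f$ embeddings that induce $\pp$ reduce to $\varphi,\varphi^p,\ldots,\varphi^{p^{f-1}}$ for an isomorphism $\varphi:\OO/\pp\to\F_{p^f}$. Moreover, $z$ maps $L$ onto $\prod_\pp(\OO/\pp)^r$, the product being over the unramified primes above $p$.

On this product, the $R$ functions $\prod_{i\in S}z_i^{a_i}$ reduce to monomials in the coordinates. Since $\ell<p$, the entries of the $a_i$ are the base $p$ digits of the exponents. So the monomials are distinct, and have degree less than $p^{f_\pp}$ in each coordinate belonging to $\pp$. They are therefore linearly independent over $\overline{\F}_p$ as functions.

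Consequently there are $R$ classes in $L/pL$ such that $\Delta(z_i(y_u))$ is a unit, and hence $\Theta\neq0$, for {\it any} representatives $y_1,\ldots,y_R$. Applying the definition of $M(L)$ to points of $p^{-1}L$, we choose the representatives so that
$$N_{k/\Q}\,Q(y_u)\leq X:=p^{2n}M(L)\qquad(1\leq u\leq R).$$

\smallskip
{\it The upper bound.} Given an embedding $\tau:\tilde k\to\R$, compute $\Theta$ with orthonormal bases. The squared length of the $u$-th column is at most $\prod_{i\in S}\tau\sigma_i(Q(y_u))^\ell$. We apply Hadamard's inequality and take the geometric mean over $\tau$, to find
\begin{equation}
\label{upper}
\|\Theta\|\leq X^{s\ell R/n}.
\end{equation}

\smallskip
{\it The lower bound.} Embed $\tilde k$ in $\overline{\Q}_q$ for any prime $q$, and let $w$ be the valuation. Let $A$ be the ring of integers of a sufficiently large finite unramified extension of $\Q_q$. Then $\OO\otimes A$ is a product of totally ramified extensions $A[\pi_j]$ of $A$, each generated by a uniformizer. Choose elements $c_j\in A$ that are distinct modulo $q$. By the Chinese remainder theorem, $\theta=(c_j+\pi_j)_j$ satisfies $\OO\otimes A=A[\theta]$.

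Put $\theta_i=\sigma_i\theta$ and let $\DD$ be the different of $k$. Then
$$2\sum_{1\leq i<j\leq n}w(\theta_i-\theta_j)=w(d),\qquad \sum_{j\neq i}w(\theta_i-\theta_j)=w(\sigma_i\DD).$$
The coordinates of each $z(y_u)$ are polynomials in $\theta$ over $A$. Since all $w(\theta_i-\theta_j)$ are nonnegative, Lemma \ref{divide} gives
$$w\big(\Delta(z_i(y_u))^2\big)\geq 2ER\sum_{i,j\in S,\ i<j}w(\theta_i-\theta_j)\geq ER\Big(w(d)-2\sum_{i\notin S}w(\sigma_i\DD)\Big).$$
This holds at every finite place of $\tilde k$. Including the factors $\det G_i$, and using $\|\sigma_i\DD\|=d^{1/n}$, we get
\begin{equation}
\label{lower}
\|\Theta\|\geq\big(2^{-n}\delta^{1/r}\big)^{s\ell R/n}\,d^{\,ER(1-2\eta)}.
\end{equation}

\smallskip
Now compare \eqref{upper} with \eqref{lower}. By $s\leq n$, \eqref{E} and \eqref{eta},
$$2^n\delta^{-1/r}X\geq d^{\,(1-2\eta)E/\ell}\geq d^{\,\gamma_r-2/\sqrt\ell-2\eta}\geq e^{-10n}d^{\,\gamma_r}.$$
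Hence $M(L)\geq(8e^{10}x^2)^{-n}\delta^{1/r}d^{\,\gamma_r}$. As $x\leq64\log^2(3\rho)$, the theorem follows.
\end{proof}

We turn to fields of bounded root discriminant. The next lemma is a standard consequence of a zero-free half-plane.

\begin{lem}
\label{primes}
Let $C\geq1$ and let $n$ be large in terms of $C$. A number field $K$ of degree at most $2n$ and absolute discriminant at most $C^n$ has at least $n^3$ prime ideals whose norm is a prime number not exceeding $n^{21}$.
\end{lem}

\begin{proof}
By \cite[Lemmas 5.4, 5.6]{LagariasOdlyzko}, there are $O_C(n\log(|t|+2))$ nontrivial zeros $\omega$ of $\zeta_K$ with $|\operatorname{Im}\omega-t|\leq1$. Moreover, at $s=\frac9{10}+it$, the value $\zeta_K'(s)/\zeta_K(s)$ differs from the sum of $1/(s-\omega)$ over these zeros by $O_C(n\log(|t|+2))$. By (B), $|s-\omega|\geq\frac1{40}$. So $\zeta_K'(s)/\zeta_K(s)\ll_C n\log(|t|+2)$ on this line.

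Let $\Lambda$ be the von Mangoldt function of $K$ and put $x=n^{20}$. Moving the line of integration to $\operatorname{Re}s=\frac9{10}$, we obtain
$$\sum_{\mathfrak a}\Lambda(\mathfrak a)e^{-N\mathfrak a/x}
=\frac{-1}{2\pi i}\int_{(2)}\frac{\zeta_K'(s)}{\zeta_K(s)}\Gamma(s)x^s\,ds=n^{20}+O_C(n^{19}).$$
The sum of $\Lambda(\mathfrak a)$ over the ideals of norm $p^j$ is at most $2n\log p$. So the ideals whose norm is not prime contribute $O(n\sqrt x)=O(n^{11})$, and those of norm greater than $nx$ contribute $O(1)$. Each remaining term is at most $21\log n$, and the lemma follows.
\end{proof}

\begin{prop}
\label{degree}
For each $0<\varepsilon<1$ there is an $n_0$ such that $M(L)>\exp(n^{1-\varepsilon})$ whenever $n\geq n_0$ and $r\geq2$.
\end{prop}

\begin{proof}
Suppose that $M:=M(L)\leq\exp(n^{1-\varepsilon})$ with $n$ large. By Theorem \ref{bound}, both $\rho$ and $\delta^{1/rn}$ are bounded by an absolute constant.

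Call a prime $\pp$ of $k$ {\it good} if $N\pp\leq n^{21}$ and there are $u,u'\in L$ with
$$Q(u)\equiv Q(u')\equiv0,\qquad b(u,u')\not\equiv0\pmod\pp.$$
We claim that there are at least $n^2$ good primes.

First let $r\geq3$. If $\pp\nmid2$ and $v_\pp(\dd)\leq r-3$, then $L/\pp L$ contains a nondegenerate ternary space over a finite field, and thus a hyperbolic plane. Every other prime divides $2$ or has $v_\pp(\dd)\geq r/3$, so there are $O(n)$ of them. The claim follows from Lemma \ref{primes} applied to $k$.

Next let $r=2$, and let $K$ be the CM field obtained by adjoining to $k$ a square root of $-\det b$. Locally at $\pp$, write $Q=a_0Y^2+a_1YZ+a_2Z^2$ in a basis of $L$. The polynomial $T^2+a_1T+a_0a_2$ defines an order in $K\otimes_k k_\pp$ whose discriminant generates $\dd$ at $\pp$. Hence the discriminant of $K/k$ divides $\dd$, and the absolute discriminant of $K$ is at most $d^2\delta$. So Lemma \ref{primes} applies to $K$. A prime of $K$ of prime norm which does not divide $2\dd$ lies above a split prime $\pp$ of the same norm, and then $L/\pp L$ is a hyperbolic plane. Only $O(n)$ primes divide $2\dd$, which proves the claim.

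Now fix a good prime $\pp$ and an element $\pi\in\pp^{-1}\setminus\OO$. Choose $y\in\pi u+L$ and $y'\in\pi u'+L$ such that $Q(y)$ and $Q(y')$ have norm at most $M$. On expanding, we see that
$$Q(y),\,Q(y')\in\pp^{-1},\qquad b(y,y')\in\pp^{-2},\qquad v_\pp(b(y,y'))=-2.$$
In particular $y,y'\neq0$. Put
$$t_\pp:=\frac{b(y,y')^2}{Q(y)Q(y')}\in k,$$
and let $\mathfrak n_\pp$ be its denominator ideal. As $v_\pp(t_\pp)\leq-2$, the prime $\pp$ divides $\mathfrak n_\pp$. In turn, $\mathfrak n_\pp$ divides the integral ideal $\pp^4Q(y)Q(y')$. Thus $N\mathfrak n_\pp\leq M^2n^{84}$, and $\mathfrak n_\pp$ has $O(n)$ prime factors.

Let $\beta_\pp$ be a root of $T^2-(t_\pp-2)T+1$. By the Cauchy--Schwarz inequality, all conjugates of $t_\pp$ lie in $[0,4]$. So all conjugates of $\beta_\pp$ have absolute value $1$. At a finite place $w$ we have $\max(|\beta_\pp|_w,|\beta_\pp|_w^{-1})=\max(1,|t_\pp|_w)$. Hence $\beta_\pp$ fails to be a unit exactly at the primes dividing $\mathfrak n_\pp$, and
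$$h(\beta_\pp)=\frac{h(\beta_\pp)+h(\beta_\pp^{-1})}{2}=\frac{\log N\mathfrak n_\pp}{2n}\leq\frac{\log M+42\log n}{n}\leq2n^{-\varepsilon}.$$

Fix an integer $m>1/\varepsilon$. For large $n$, the claim lets us choose good primes $\pp_1,\ldots,\pp_m$ successively, so that $\pp_j\nmid\mathfrak n_{\pp_i}$ for $i<j$. At a place above $\pp_j$, the numbers $\beta_{\pp_1},\ldots,\beta_{\pp_{j-1}}$ are units and $\beta_{\pp_j}$ is not. So the $\beta_{\pp_j}$ are multiplicatively independent. They lie in a field of degree at most $2^mn$, and (A) yields
$$(2n^{-\varepsilon})^m\geq\frac{c_m}{2^mn\,(\log(3\cdot2^mn))^{\kappa_m}}.$$
Since $m\varepsilon>1$, this is false for large $n$.
\end{proof}

\begin{proof}[Proof of Thm. \ref{finite}]
Let $M(L)\leq B$. Proposition \ref{degree} bounds $n$, and then Theorem \ref{bound} bounds $d$. By Hermite's theorem we may assume that $k$ is fixed.

We next bound $r$. Each class in $L/2L$ contains a vector $y$ with $N_{k/\Q}\,Q(y)\leq4^nB$. Up to squares of units, $\OO$ has finitely many elements of norm bounded in absolute value. So there is a finite set $\mathcal T\subset\OO$, depending only on $k$ and $B$, such that each of these $y$ satisfies $Q(\alpha y)\in\mathcal T$ for some unit $\alpha$.

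Let $a\in\mathcal T$ be totally positive, with trace $\mu$. We count the vectors $y\in L$ with $Q(y)=a$ by the usual polynomial argument for sets with few distances, cf. \cite{DGS}. For two distinct such vectors, $\operatorname{Tr}b(y,z)$ is an integer in $[-2\mu,2\mu)$, whereas $\operatorname{Tr}b(y,y)=2\mu$. Therefore the polynomials
$$z\longmapsto\prod_{j=-2\mu}^{2\mu-1}\big(\operatorname{Tr}b(y,z)-j\big),$$
one for each $y$, are linearly independent. They have degree $4\mu$ in $rn$ variables, so there are at most $(rn+1)^{4\mu}$ of them. The units take at most $2^n$ values modulo $2$. We conclude that $|L/2L|=2^{rn}$ is bounded by a fixed polynomial in $r$. Thus $r$ is bounded, and by Theorem \ref{bound} so is $\delta$.

The form $\operatorname{Tr}b$ makes $L$ a positive definite integral $\Z$-lattice of rank $rn$ and determinant $\delta d^r$. By reduction theory, there are finitely many such lattices up to isometry. On each of them, an element $a$ of a fixed $\Z$-basis of $\OO$ must act with operator norm $\max_i|\sigma_ia|$, so finitely many $\OO$-module structures can occur. The module structure and the trace form determine $b$, through $\operatorname{Tr}(a\,b(x,y))=\operatorname{Tr}b(ax,y)$.
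\end{proof}

\begin{proof}[Proof of Cor. \ref{coro}]
For the ring of integers of $K$ with its norm form, $\dd$ is the discriminant of $K/k$. So $D=d^2\delta$, whence $\delta^{1/2}d^{1/3}\geq D^{1/6}$ and $\rho\leq D^{1/2n}$. Theorem \ref{bound} gives (i). Part (ii) follows because the root discriminant $D^{1/2n}$ of a cyclotomic field tends to infinity. Part (iii) follows from Theorem \ref{finite}, since $K=k(\sqrt{-\det b})$ is determined by $(k,L)$.
\end{proof}

\begin{rem}
\label{sharp}
For no $r$ can $\gamma_r$ be replaced in Theorem \ref{bound} by a number greater than $1$.

To see this, let $n$ be a power of $2$, let $\zeta$ be a primitive $4n$-th root of unity and take $k=\Q(\zeta+\zeta^{-1})$. Then $d=2^{n-1}n^n$. The basis of $\OO$ formed by $1$ and the $\zeta^j+\zeta^{-j}$, $0<j<n$, is orthogonal for the trace form, with squared lengths at most $2n$.

Let $L=\OO^r$ and let $Q$ be the sum of $r$ squares. Rounding coordinates gives, for each $\xi\in V$, some $x\in L$ with $\operatorname{Tr}Q(\xi-x)\leq rn^2/2$. By the inequality between the arithmetic and geometric means,
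$$M(L)\leq(rn/2)^n=2\,(r/4)^n\,d.$$
The assertion follows, because $\rho\to\infty$ with $n$.
\end{rem}

\end{document}
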